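\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[a4paper, hmargin={3cm,3cm}, centering]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem*{remarks*}{Remarks}

\newcommand{\E}{{\mathbb E}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\mob}{\boldsymbol{\mu}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
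\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Pointwise convergence for Hardy sequences along primes]{The pointwise ergodic theorem for Hardy field sequences along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the Hardy field functions $a$ of subquadratic growth for which ergodic averages along $\fl{a(p)}$, $p$ prime, converge almost everywhere. For $a(t)=\lambda t+s(t)$, with $\lambda\neq0$ and $s$ unbounded and sublinear, convergence holds for all functions in $L^r$, $r>1$, if $|s(t)|\gg\log t\,\log\log\log t$. Otherwise it fails already for indicator functions. We also prove convergence for every Hardy field function of polynomial growth that exceeds some positive power of $t$ and stays away from each real polynomial by more than any power of $\log t$. The proofs pass to the suspension flow. There, near the threshold, we replace the primes up to $N$ by the integers with no prime factor below a power of $\log\log N$.
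\end{abstract}

\maketitle

\section{Introduction and main results}

A {\em system} $(X,\mathcal X,\mu,T)$ is a standard probability space with an invertible measure preserving transformation. Given $a:[2,\infty)\to\R$ and a function $f$ on $X$, we consider the averages
$$
\cA_Nf(x)=\frac1{\pi(N)}\sum_{p\leq N}f(T^{\fl{a(p)}}x),
$$
where $p$ runs over the primes and $\pi(N)$ counts the primes up to $N$.

\medskip

Bellow (\cite{Bel}) asked for a description of the sequences along which the pointwise ergodic theorem holds, and singled out the primes as a test case. Bourgain and Wierdl (\cite{Bo1}, \cite{Wie}) settled that case:

\begin{theorem*}
Let $a(t)=t$ and $r>1$. For every system and every $f\in L^r(\mu)$, the averages $\cA_Nf$ converge almost everywhere, and $\norm{\sup_N|\cA_Nf|}_r\ll_r\norm f_r$.
\end{theorem*}

Nair (\cite{Nai}) extended this to integer polynomials $a$, and LaVictoire (\cite{LaV}) showed that it fails for $r=1$.

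\begin{definition*}
A {\em Hardy field} is a field of germs at $+\infty$ of real functions that is closed under differentiation. A {\em Hardy function} is a function whose germ lies in some Hardy field. It has {\em polynomial growth} if it is $O(t^C)$ for some $C$.
\end{definition*}

Boshernitzan, Kolesnik, Quas and Wierdl (\cite{BKQW}) took up the problem of deciding, from the distance between a Hardy function $a$ and the polynomials, whether the pointwise ergodic theorem holds along $(\fl{a(n)})$. They found that slowly growing terms matter: the theorem fails along $\fl{n^2+\log n}$ but holds along $\fl{\sqrt2n^2+n+\log n}$. See \cite{DMW} for a recent account.

We study the same problem along the primes. Mean convergence was treated by Bergelson, Kolesnik and Son (\cite{BKS}) and, for multiple averages, by Koutsogiannis and Tsinas (\cite{KT}). Pointwise convergence along $\fl{p^c}$ was proved by Bahnson, Daskalakis, Dohadwala and Shah (\cite{BDDS}) for $1<c<4/3$, and recently by Fragkos (\cite{Fra}) for every $c>1$. To our knowledge, the question was open even for $\fl{p+\log^2p}$.

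\begin{definition*}
We call $a$ {\em good along the primes} if $\cA_Nf$ converges almost everywhere for every system, every $r>1$ and every $f\in L^r(\mu)$. We call $a$ {\em sweeping along the primes} if, for every aperiodic system and every $\varepsilon>0$, there is a set $Z$ with $\mu(Z)<\varepsilon$ and $\limsup_N\cA_N\one_Z=1$ almost everywhere.
\end{definition*}

In the second case Fatou's lemma shows that $\cA_N\one_Z$ diverges on a set of measure greater than $1-\varepsilon$. Our main result locates the exact point at which one behaviour turns into the other. We write $\cI$ for the $\sigma$-algebra of invariant sets.

\begin{theorem}\label{T:1}
Let $a(t)=\lambda t+s(t)$, where $\lambda\neq0$ and $s$ is a Hardy function with $|s(t)|\to\infty$ and $s(t)/t\to0$. Put
$$
\ell=\lim_{t\to\infty}\frac{|s(t)|}{\log t\,\log\log\log t}\in[0,\infty].
$$
\begin{enumerate}
\item[(i)] If $\ell>0$, then $a$ is good along the primes, and the limit of $\cA_Nf$ is $\E(f|\cI)$.
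\item[(ii)] If $\ell=0$, then $a$ is sweeping along the primes.
\end{enumerate}
\end{theorem}

\begin{remark*}
The triple logarithm arises as follows. While $p$ runs through $[N/2,N]$, the term $s(p)$ moves through a window of length about $w=N|s'(N)|$. As $N$ varies, this window visits every residue class to a modulus $W$ of size about $\log N$. The primes lie in the reduced classes modulo $W$, whose density can be as small as about $1/\log\log W$. So the window hides this arithmetic structure only when $w\gg\log\log\log N$.
\end{remark*}

Further from the polynomials a simpler argument applies, with no restriction on the rate of polynomial growth.

\begin{theorem}\label{T:2}
Let $a$ be a Hardy function of polynomial growth with $|a(t)|\gg t^\varepsilon$ for some $\varepsilon>0$. Suppose that $|a(t)-P(t)|/(\log t)^B\to\infty$ for every $P\in\R[t]$ and every $B>0$. Then $a$ is good along the primes, and the limit of $\cA_Nf$ is $\E(f|\cI)$.
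\end{theorem}

This contains pointwise convergence along $\fl{p^c}$ for all non-integer $c>0$. As an application of the two theorems, we solve the classification problem for all functions of subquadratic growth.

\begin{theorem}\label{T:3}
Let $a$ be a Hardy function with $a(t)/t^2\to0$. Then $a$ is sweeping along the primes in the following two cases, and good along the primes in every other case:
\begin{enumerate}
\item[(i)] $|a(t)|\to\infty$ and $a(t)/t^\varepsilon\to0$ for every $\varepsilon>0$;
\item[(ii)] for some $\lambda\neq0$, the function $a(t)-\lambda t$ is unbounded and is $o(\log t\,\log\log\log t)$.
\end{enumerate}
\end{theorem}

\begin{remarks*}
i) The functions $t+(\log t)^c$ with $c>1$, $t+\log t\log\log\log t$, $t\log t$, $t/\log t$ and $t^2+\sqrt t$ are all good along the primes. The function $t+\log t\sqrt{\log\log\log t}$ is sweeping, although its averages converge in the mean by \cite{BKS}.

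\medskip

\noindent ii) We do not treat functions that lie within a power of $\log t$ of a polynomial of degree at least two. Together with Theorem~\ref{T:3}(i), whose proof is in Section~\ref{S:5}, our results decide all other Hardy functions of polynomial growth.
\end{remarks*}

The passage from integer parts to a flow goes back to Bourgain (\cite{Bo1}) and Lesigne (\cite{Les}). We use it in the form given for primes by Koutsogiannis (\cite{Kou}): the fibre coordinate is confined to a short interval, and the primes for which $a(p)$ is close to an integer are discarded. The treatment of Hardy phases at primes by Taylor expansion on short intervals comes from \cite{KT}, and the major arc approximation follows \cite{Bo1} and \cite{Wie}. The divergence argument adapts the mechanism behind the examples of \cite{BJR} and \cite{BKQW}. The steps specific to the threshold are Lemmas~\ref{L:main}, \ref{L:E2} and~\ref{L:E3}.

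\medskip

\noindent{\bf Notation.} We write $e(t)=e^{2\pi it}$, $\norm t$ for the distance from $t$ to $\Z$, and $\log_3t=\log\log\log t$. The relation $g\prec h$ means $g/h\to0$. The von Mangoldt, M\"obius and Euler functions are $\Lambda$, $\mob$ and $\phi$. For an integrable function or finite measure $G$ on $\R$ we put
$$
\widehat G(\xi)=\int e(\xi t)\,dG(t),\qquad G\star f(u)=\int f(u+t)\,dG(t),
$$
and $\widetilde G$ is the reflection of $G$. Ordinary convolution is denoted by $*$. We write $\cM$ for the Hardy--Littlewood maximal operator, $\cM_\rho f=(\cM|f|^\rho)^{1/\rho}$, and $m'=m/(m-1)$. Implied constants may depend on $a$, on the cutoffs $\psi,\chi$ below and on fixed exponents, but never on scales, frequencies or $f$.

\section{Definitions and tools}

Here we collect what we need about Hardy functions, primes, Ramanujan sums and flows.

\medskip

Every Hardy field lies in one that contains $t$ and the real constants and is closed under $\exp$ and $\log|\cdot|$ (see \cite{Bos}). We always work in such a field. Its elements are eventually monotone, and each quotient has a limit in $[-\infty,\infty]$, so L'H\^opital's rule is always available. For $g\neq0$ let $\ord g=\lim\log|g(t)|/\log t$. When this is finite,
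\begin{equation}\label{E:rv}
tg'(t)/g(t)\to\ord g,\qquad\text{and}\qquad g(tv)/g(t)\to v^{\ord g}\ \text{ locally uniformly in }v>0.
\end{equation}
We call $s$ {\em slow} if $|s(t)|\to\infty$ and $\ord s=0$. For such $s$ we set
$$
w(t)=t|s'(t)|.
$$

\begin{lemma}\label{L:hardy}
Let $a$ be a Hardy function of polynomial growth. Then $a=P+s$ with $P\in\R[t]$, where either $s\to0$, or $t^{j-1}\prec s\prec t^j$ and $t^j$ divides $P$ for some $j\in\N$. In the second case $\ord s^{(i)}=\ord s-i$ for all $i\geq0$.

If $s$ is slow, then $\ord w=0$ and $|s^{(i)}(t)|\asymp_i w(t)t^{-i}$ for $i\geq1$. Moreover $|s|/(\log t\log_3t)$ and $w/\log_3t$ have the same limit, and $s$ dominates all powers of $\log t$ if and only if $w$ does.
\end{lemma}

\begin{proof}
For the decomposition, subtract monomials from $a$ for as long as the remainder is asymptotic to one. In the second case each $|s^{(i)}|$ tends to $0$ or to $\infty$, by L'H\^opital's rule. If $g$ has finite order and $|g|$ tends to $0$ or $\infty$, then $\ord g'=\ord g-1$. This is clear from \eqref{E:rv} when $\ord g\neq0$. When $\ord g=0$ we get $\ord g'\leq-1$, and strict inequality would make $g$ a constant plus $O(t^{-\varepsilon})$, which is impossible. The statements about slow $s$ follow from \eqref{E:rv} and L'H\^opital's rule.
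\end{proof}

We use two results on primes in short intervals. The second is a weak consequence of the Bombieri--Vinogradov theorem for short intervals.

\begin{theorem}[{\cite[Theorem~1.3]{MS}}]\label{T:MS}
Fix $\vartheta\in(2/3,1)$, $d\in\N$ and $A\geq2$. There is $C$ with the following property. Let $x$ be a large integer, $H=x^\vartheta$ and $g(n)=\sum_{j=1}^d\alpha_j(n-x)^j$ with real $\alpha_j$. If
$$
\Big|\sum_{x<n\leq x+H}\Lambda(n)e(g(n))\Big|\geq H(\log x)^{-A},
$$
then some positive integer $q\leq(\log x)^C$ satisfies $\norm{q\alpha_j}\leq(\log x)^CH^{-j}$ for $1\leq j\leq d$.
\end{theorem}

\begin{theorem}[\cite{PPS}]\label{T:PPS}
Fix $A,C>0$. Uniformly for $q\leq(\log x)^C$, $(b,q)=1$ and $H\leq x^{2/3}$,
$$
\sum_{\substack{x<n\leq x+H\\ n\equiv b\ (\mathrm{mod}\ q)}}\Lambda(n)=\frac H{\phi(q)}+O\big(x^{2/3}(\log x)^{-A}\big).
$$
\end{theorem}

From now on $N=2^k$ with $k$ large, except when $N$ is the index of $\cA_N$. We fix $\psi\in C_c^\infty(0,\infty)$ with $\psi\geq0$ and $\int\psi=1$, and put $\psi_N(t)=N^{-1}\psi(t/N)$.

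\begin{lemma}\label{L:major}
Fix $A,C>0$. Let $u:\Z\to\mathbb C$ have period $q\leq k^C$ and satisfy $|u|\leq1$, and let $\bar u$ be its mean over the reduced classes modulo $q$. Let $g$ be real, with $|g'(t)|\leq N^{-7/10}$ for $t\asymp N$. Then
$$
\sum_n\Lambda(n)u(n)\psi_N(n)e(g(n))=\bar u\int\psi(v)e(g(Nv))\,dv+O(k^{-A}).
$$
\end{lemma}

\begin{proof}
Cut the range of $n$ into intervals $(x,x+x^{2/3}]$. On each of them $\psi(n/N)e(g(n))$ varies by $O(N^{-1/30})$. Apply Theorem~\ref{T:PPS}, with a larger exponent in place of $A$, to each reduced class. The other classes contain only powers of primes dividing $q$ and are negligible.
\end{proof}

Let $c_q(n)=\sum_{b\bmod q,\,(b,q)=1}e(bn/q)$ be the Ramanujan sum. For a finite set $\cQ\subset\N$ put
$$
\Lambda_\cQ(n)=\sum_{q\in\cQ}\frac{\mob(q)}{\phi(q)}c_q(n).
$$
If $\cD_W$ is the set of divisors of a squarefree number $W$, then multiplicativity gives
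$$
\Lambda_W(n):=\Lambda_{\cD_W}(n)=\frac W{\phi(W)}\one_{(n,W)=1}.
$$
The next two lemmas are crude forms of estimates of Bourgain (\cite{Bo2}) and of Montgomery and Vaughan (\cite{MV}) respectively.

\begin{lemma}\label{L:ram}
For each $m\in\N$ there is $C_m$ such that, whenever $\cQ\subset[1,Q]$ and $I$ is an interval of length at least $Q^m$,
$$
\frac1{|I|}\sum_{n\in I}|\Lambda_\cQ(n)|^m\ll_m(\log2Q)^{mC_m}.
$$
\end{lemma}

\begin{proof}
Since $|c_q(n)|\leq\sum_{d\mid(q,n)}d$, we have $|\Lambda_\cQ(n)|\ll(\log2Q)^2\,\#\{d\leq Q:d\mid n\}$. The $m$-th moment of the last factor over $I$ is at most
$$
2\sum_{d_1,\ldots,d_m\leq Q}\frac1{\operatorname{lcm}(d_1,\ldots,d_m)}\leq2\prod_{p\leq Q}\sum_{j\geq0}\frac{(j+1)^m}{p^j}\ll_m(\log2Q)^{2^m}.\qedhere
$$
\end{proof}

\begin{lemma}\label{L:red}
For squarefree $W$ and $h,m\in\N$,
$$
\frac1W\sum_{n\bmod W}\Big(\frac1h\sum_{i=1}^h\Lambda_W(n+i)\Big)^m\ll_m\Big(1+\frac W{\phi(W)h}\Big)^{m-1}.
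$$
\end{lemma}

\begin{proof}
Expand the power, and consider an $m$-tuple of shifts whose distinct values are $i_1,\ldots,i_u$. Suppose these occupy $n_p$ classes modulo $p$. The mean of the corresponding product is
$$
\Big(\frac W{\phi(W)}\Big)^{m-u}\prod_{p\mid W}\Big(1-\frac{n_p}p\Big)\Big(1-\frac1p\Big)^{-u}.
$$
The factor at $p$ is at most $1$ if $n_p=u$, and otherwise $p$ divides some difference $i_b-i_c$. So the product over $p$ is at most $\prod_{b<c}\big(|i_b-i_c|/\phi(|i_b-i_c|)\big)^u$. By H\"older's inequality and the bound $\sum_{d\leq h}(d/\phi(d))^C\ll_Ch$, the sum of this over distinct $i_1,\ldots,i_u\leq h$ is $O_m(h^u)$. Now sum over $1\leq u\leq m$.
\end{proof}

We group the scales into the blocks
$$
\cK_l=\{k:J_l\leq k<J_l^2\},\qquad J_l=2^{2^l}.
$$
Given integers $B\geq3$ and $D\geq2$, we attach to the $l$-th block the parameters
\begin{equation}\label{E:par}
Q_l=J_l^{2B},\qquad y_l=2^{Dl},\qquad W_l=\prod_{p\leq y_l}p.
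\end{equation}
For large $l$ and $k\in\cK_l$, the estimates of Chebyshev and Mertens give
\begin{equation}\label{E:sizes}
k^B\leq Q_l\leq k^{2B},\qquad\log W_l\ll(\log J_l)^D,\qquad \frac{W_l}{\phi(W_l)}\asymp l\asymp\log_3N.
\end{equation}
Let $\cR_l$ be the symmetric difference of $\N\cap[1,Q_l]$ and $\cD_{W_l}$.

\begin{lemma}\label{L:sing}
For large $l$, the function $\mathfrak S_l(n)=\sum_{q\in\cR_l}\mob(q)^2\phi(q)^{-2}c_q(n)$ satisfies
$$
|\mathfrak S_l(n)|\ll l\,2^l/y_l+\tau_l(n),
$$
where $\tau_l\geq0$ has mean $O(J_l^{-3})$ on every interval of length at least $2^{J_l}$.
\end{lemma}

\begin{proof}
We drop the index $l$ from $J,Q,y,W,\tau$. For squarefree $q$ we have $|c_q(n)|/\phi(q)^2=\prod_{p\mid q}u_p$, where $u_p=(p-1)^{-1}$ if $p\mid n$ and $u_p=(p-1)^{-2}$ otherwise. A squarefree $q\leq Q$ that does not divide $W$ has a prime factor in $(y,Q]$. So these $q$ contribute at most
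\begin{equation}\label{E:rough}
\prod_{p\leq y}(1+u_p)\Big(\prod_{y<p\leq Q}(1+u_p)-1\Big).
\end{equation}
Put $h=\lceil4\log J\rceil\asymp2^l$. If $n$ is divisible by fewer than $h$ primes up to $Q$, then $\sum_{y<p\leq Q}u_p\leq(h+2)/y$, and \eqref{E:rough} is $O(l2^l/y)$. For the other $n$ we bound \eqref{E:rough} by $O(\log Q)$ and put it into $\tau$. In an interval of length at least $2^J\geq Q^h$, these $n$ have proportion at most
$$
\frac2{h!}\Big(\sum_{p\leq Q}\frac1p\Big)^h\leq2\Big(\frac{O(l)}h\Big)^h\leq2e^{-h}\leq2J^{-4}.
$$
We also put into $\tau$ the absolute values of the terms with $q\mid W$ and $q>Q$. The mean of $|c_q|$ over a period is at most the number of divisors of $q$, and $W\leq2^J$. So these terms have mean $O(Q^{-1/2})=O(J^{-3})$.
\end{proof}

Finally we turn to flows. For a jointly measurable measure preserving flow $(T_t)_{t\in\R}$ on a probability space $Y$ and $G\in L^1(\R)$, put $G\star F(z)=\int G(t)F(T_tz)\,dt$. Calder\'on's transference principle (\cite{Cal}) says that a bound on $L^r(\R)$ for
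$$
\sup_k|G_k\star f|\qquad\text{or for}\qquad\Big(\sum_l\sup_{k\in\cK_l}|G_k\star f|^2\Big)^{1/2}
$$
implies the same bound on $L^r(Y)$. The {\em suspension} of a system is the flow on $Y=X\times[0,1)$, with the product of $\mu$ and Lebesgue measure, given by
$$
T_t(x,u)=(T^{\fl{u+t}}x,\{u+t\}).
$$
If $F(x,u)=f(x)$, then the projection of $F$ on the flow invariant functions is $\E(f|\cI)(x)$.

\section{Main estimates}

Fix an even Schwartz function $\chi\geq0$ with $\int\chi=1$ and $\widehat\chi$ compactly supported. Put
$$
\sigma_k=\sum_n\Lambda(n)\psi_N(n)\,\delta_{a(n)},\qquad K_k=\sigma_k*\chi.
$$
By Chebyshev's estimate, $\norm{K_k}_1\ll1$. This section is devoted to the following statement about functions on $\R$.

\begin{proposition}\label{P:main}
Suppose that either
\begin{enumerate}
\item[(A)] $a$ satisfies the hypotheses of Theorem~\ref{T:2}, or
\item[(B)] $a(t)=\lambda t+s(t)$, where $\lambda\neq0$, $s$ is slow and $w(t)\gg\log_3t$.
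\end{enumerate}
Let $1<r<2$. Then for all large $k$ we can write $K_k=M_k+E_k$, with $M_k,E_k\in L^1(\R)$, so that:
\begin{enumerate}
\item[(a)] $\norm{\sup_k|M_k\star f|}_\rho\ll_\rho\norm f_\rho$ for every $\rho>1$;
\item[(b)] $\int M_k\to1$, and $\norm{M_k(\cdot+u)-M_k}_1\to0$ for every $u\in\R$;
\item[(c)] $\norm{\sup_k|E_k\star f|}_r\ll\norm f_r$, and $\sum_l\norm{\sup_{k\in\cK_l}|E_k\star f|}_2^2\ll\norm f_2^2$.
\end{enumerate}
\end{proposition}

\begin{remark*}
Both cases use the following observation. Suppose that $h_k\to h$ in $C^1$ on a compact interval containing the support of $\psi$, that $h'$ does not vanish there, and that $|L_k|\to\infty$. Then the image of $\psi(v)\,dv$ under $v\mapsto t_k+L_kh_k(v)$ has a density $\omega_k$ satisfying
\begin{equation}\label{E:dens}
\omega_k(t)\ll|L_k|^{-1}\one_{|t-t_k|\ll|L_k|},\qquad\norm{\omega_k(\cdot+u)-\omega_k}_1\to0\quad(u\in\R).
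\end{equation}
Indeed, the densities of the images under $h_k$ have supports in a fixed compact set and converge uniformly to a continuous function.
\end{remark*}

We begin with case (A), where the only major arc is the one at zero.

\begin{lemma}\label{L:far}
In case {\rm(A)}, for every $A\geq2$ and uniformly for $\xi$ in a bounded set,
$$
\widehat\sigma_k(\xi)=\int\psi(v)e(\xi a(Nv))\,dv+O(k^{-A}).
$$
\end{lemma}

\begin{proof}
Write $a=P+s$ as in Lemma~\ref{L:hardy}. The hypothesis excludes $s\to0$. Put $c=\ord a>0$ and $\gamma=\ord s\in[0,c]$. Let $\eta=\min(\gamma,1)/10$ if $\gamma>0$, and $\eta=1/10$ if $\gamma=0$.

If $|\xi|\leq N^{-c+\eta}$, we apply Lemma~\ref{L:major} with $u=1$ and $g=\xi a$. So assume $|\xi|>N^{-c+\eta}$. The first derivative test bounds the integral by $O(|\xi a(N)|^{-1})=O(N^{-\eta/2})$, and it remains to show that $\widehat\sigma_k(\xi)=O(k^{-A})$. Put $j_0=\fl c+2$ and $\vartheta=1-\eta/(4j_0)$. Cover the range of $n$ by consecutive intervals $(x,x+H]$, with $x\asymp N$ an integer and $H=x^\vartheta$. Note that
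\begin{equation}\label{E:H}
H^{-j}\ll N^{-j+\eta/4}\qquad(1\leq j\leq j_0).
\end{equation}

Suppose first that $\gamma>0$. We claim that for some $1\leq j\leq j_0$,
\begin{equation}\label{E:der}
N^{-j+\eta/2}\leq|\xi a^{(j)}(x)|\leq N^{-\eta/2}\qquad(x\asymp N).
\end{equation}
If $|\xi|\geq N^{-\gamma+\eta}$, take $j=j_0$; this works because $\ord a^{(j_0)}=\gamma-j_0<-1$. Otherwise $\gamma<c=\deg P$ and we take $j=c$, for which $a^{(j)}$ has a finite nonzero limit. This proves the claim.

On each $(x,x+H]$, the function $\xi a$ agrees up to $O(N^{-1})$ with its Taylor polynomial of a sufficiently large fixed degree. By \eqref{E:H} and \eqref{E:der}, the $j$-th Taylor coefficient violates the conclusion of Theorem~\ref{T:MS} for every $q\leq(\log x)^C$. Hence each interval contributes $O(Hk^{-A})$ to $\sum\Lambda(n)e(\xi a(n))$. Since $\psi(n/N)$ varies by $O(H/N)$ on each interval, we are done.

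Now suppose that $\gamma=0$. Then $s$ is slow, $w$ dominates every power of $\log t$, and $P$ has degree $d=c\geq1$. On each interval $s$ varies by $N^{\vartheta-1+o(1)}$. So we are done unless $|\sum\Lambda(n)e(\xi P(n))|\geq H(\log x)^{-A}$ on one of the intervals. In that case Theorem~\ref{T:MS} gives $q\leq k^C$ and integers $b_j$ with
$$
\xi P(t)=\xi P(x)+\sum_{j=1}^d\frac{b_j}q(t-x)^j+P_0(t),\qquad P_0(t)=\sum_{j=1}^d\varepsilon_j(t-x)^j,\quad|\varepsilon_j|\leq k^CH^{-j}.
$$
Compare leading coefficients. By \eqref{E:H} and $|\xi|>N^{-d+\eta}$ we get $b_d\neq0$, and so $|\xi|\gg k^{-C}$. Also $|P_0'(t)|\ll k^CN^{-1+\eta/4}$ for all $t\asymp N$. Lemma~\ref{L:major}, with $g=P_0+\xi s$, now gives
$$
|\widehat\sigma_k(\xi)|\leq\Big|\int\psi(v)e\big(P_0(Nv)+\xi s(Nv)\big)\,dv\Big|+O(k^{-A}).
$$
The $(d+1)$-th derivative of the phase has size $\asymp|\xi|w(N)$. By van der Corput's lemma (\cite[Chapter~VIII]{St}), the integral is $O\big((|\xi|w(N))^{-1/(d+1)}\big)=O(k^{-A})$.
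\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main} in case {\rm(A)}]
Let $\omega_k$ be the image of $\psi(v)\,dv$ under $v\mapsto a(Nv)$, and put $M_k=\omega_k*\chi$. By \eqref{E:rv}, $a(Nv)/a(N)\to v^{\ord a}$ in $C^1$. So \eqref{E:dens} holds with $t_k=0$ and $L_k=a(N)$. This gives (b), and also $|M_k\star f|\ll\cM(\chi\star f)$, which gives (a). Next, $\norm{E_k}_1\ll1$, and $\norm{\widehat E_k}_\infty\ll k^{-A}$ for every $A$ by Lemma~\ref{L:far}. By interpolation, $E_k$ has operator norm $O(k^{-2})$ on $L^r$ and on $L^2$. This gives (c).
\end{proof}

We turn to case (B). Dilating $\R$ by $\lambda$ replaces $\chi$ by another function of the same kind, so we may assume that $a(t)=t+s(t)$. Now let $\omega_k$ be the image of $\psi(v)\,dv$ under $v\mapsto s(Nv)$. By \eqref{E:rv} applied to $s'$, we have $(s(Nv)-s(N))/(Ns'(N))\to\log v$ in $C^1$. So \eqref{E:dens} holds with $t_k=s(N)$ and $|L_k|=w(N)$.

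For rational $\beta$, let $q_\beta$ be its denominator and put $\kappa(\beta)=\widehat\chi(\beta)\mob(q_\beta)/\phi(q_\beta)$. Only a bounded set of $\beta$ has $\kappa(\beta)\neq0$, and $O(Q^2)$ of these have $q_\beta\leq Q$. Poisson summation gives
$$
\nu_\cQ(t):=\sum_{n\in\Z}\Lambda_\cQ(n)\chi(t-n)=\sum_{q_\beta\in\cQ}\kappa(\beta)e(-\beta t).
$$
We use two models for $K_k$:
$$
U_k^\cQ(t)=\psi_N(t)\,\nu_\cQ(t-s(t)),\qquad V_k^\cQ(t)=\psi_N(t)\,(\omega_k*\nu_\cQ)(t).
$$
In the first, the shift $s(t)$ depends on the position $t$. In the second, it is averaged over its whole window at each position. With
$$
I_k(\beta,\theta)=\int\psi(v)e\big(N\theta v+\beta s(Nv)\big)\,dv,
$$
their Fourier transforms are
\begin{equation}\label{E:UV}
\widehat{U_k^\cQ}(\xi)=\sum_{q_\beta\in\cQ}\kappa(\beta)I_k(\beta,\xi-\beta),\qquad\widehat{V_k^\cQ}(\xi)=\sum_{q_\beta\in\cQ}\kappa(\beta)I_k(\beta,0)I_k(0,\xi-\beta).
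\end{equation}
The phase of $I_k$ has the monotone derivative $N\theta+\beta Ns'(Nv)$. By the first derivative test there is a constant $C_0$ such that
\begin{equation}\label{E:nonst}
|I_k(\beta,\theta)|\ll(N|\theta|)^{-1}\qquad\text{unless}\quad C_0^{-1}|\beta s'(N)|\leq|\theta|\leq C_0|\beta s'(N)|.
\end{equation}
Since $|s'(N)|=N^{-1+o(1)}$, this bound holds whenever $\beta$ is bounded and $|\theta|\geq N^{-3/4}$.

For $k\in\cK_l$ we use the parameters \eqref{E:par} and abbreviate $\N\cap[1,Q_l]$ to $[Q_l]$. We define
$$
M_k=V_k^{\cD_{W_l}},\qquad E_k^1=K_k-U_k^{[Q_l]},\qquad E_k^2=U_k^{[Q_l]}-V_k^{[Q_l]},\qquad E_k^3=V_k^{[Q_l]}-M_k,
$$
so that $E_k=E_k^1+E_k^2+E_k^3$. The integers $B$ and $D$ are chosen at the end, and $l$ is always large in terms of all fixed exponents.

\begin{lemma}\label{L:hol}
Let $m\geq2$, $\cQ\subset[1,Q]$ and $Q^m\leq N$. Then $\norm{U_k^\cQ}_1\ll(\log2Q)^{C_m}$ and
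$$
|U_k^\cQ\star f|+|V_k^\cQ\star f|\ll(\log2Q)^{C_m}\cM_{m'}f.
$$
\end{lemma}

\begin{proof}
By Jensen's inequality, $|\nu_\cQ(t)|^m\ll\sum_n|\Lambda_\cQ(n)|^m\chi(t-n)$. So, by Lemma~\ref{L:ram}, $|\nu_\cQ|^m$ has mean $O((\log2Q)^{mC_m})$ on every interval of length at least $N$. The same holds for $\omega_k*\nu_\cQ$ by Minkowski's inequality. It also holds for $\nu_\cQ(t-s(t))$ on the range $t\asymp N$, since $s'\to0$. Now apply H\"older's inequality.
\end{proof}

The next lemma is the only place where the lower bound on $w$ is used in full.

\begin{lemma}\label{L:main}
For every integer $m\geq2$ we have $|M_k\star f|\ll_m\cM_{m'}f$. Moreover, $M_k$ satisfies {\rm(a)} and {\rm(b)}.
\end{lemma}

\begin{proof}
Put $W=W_l$ and $\varrho_k=\omega_k*\nu_{\cD_W}$, so that $M_k=\psi_N\varrho_k$. The function $\varrho_k$ is non-negative, has period $W=N^{o(1)}$ and has mean $1$. It is the convolution of $\chi$ with $t\mapsto\sum_n\Lambda_W(n)\omega_k(t-n)$. By \eqref{E:dens}, this last sum is
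$$
\ll\frac1h\sum_{i=1}^h\Lambda_W(\fl t+n_k+i)
$$
for some integers $n_k$ and $h\asymp w(N)$. By hypothesis and \eqref{E:sizes}, $h\gg W/\phi(W)$. Lemma~\ref{L:red} and Minkowski's inequality therefore show that $\varrho_k^m$ has mean $O_m(1)$. H\"older's inequality gives the first claim, and (a) follows on taking $m$ large.

Periodicity gives $\int M_k=1+O(W/N)$, and also
$$
\norm{M_k(\cdot+u)-M_k}_1\ll\frac{|u|}N+\frac1W\int_0^W|\varrho_k(t+u)-\varrho_k(t)|\,dt\leq\frac{|u|}N+\norm{\omega_k(\cdot+u)-\omega_k}_1.
$$
This tends to $0$ by \eqref{E:dens}.
\end{proof}

\begin{lemma}\label{L:E1}
Let $A\geq2$. If $B$ is large enough in terms of $A$, then $\norm{\widehat{E_k^1}}_\infty\ll k^{-A}$.
\end{lemma}

\begin{proof}
Call $\beta$ a {\em neighbour} of $\xi$ if $q_\beta\leq Q_l$ and $|\xi-\beta|\leq k^BN^{-3/4}$. Each $\xi$ has at most one neighbour. By \eqref{E:nonst}, all other $\beta$ together contribute $O(Q_l^2N^{-1/4})$ to the transform of $U_k^{[Q_l]}$. So we may assume that $\xi$ lies within distance $1$ of the support of $\widehat\chi$.

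Suppose that $\xi$ has no neighbour. For large $B$, Theorem~\ref{T:MS} with $d=1$ and $\vartheta=3/4$ gives $\sum\Lambda(n)e(\xi n)\ll x^{3/4}k^{-A}$ on every interval $(x,x+x^{3/4}]$ with $x\asymp N$. On such an interval $\psi(n/N)e(\xi s(n))$ varies by $N^{-1/4+o(1)}$. Hence $\widehat\sigma_k(\xi)\ll k^{-A}$, as required.

Suppose that $\xi=\beta+\theta$ with $\beta$ a neighbour. Lemma~\ref{L:major}, with $u(n)=e(\beta n)$ and $g(t)=\theta t+\xi s(t)$, gives
$$
\widehat K_k(\xi)=\widehat\chi(\xi)\frac{\mob(q_\beta)}{\phi(q_\beta)}\int\psi(v)e\big(N\theta v+\xi s(Nv)\big)\,dv+O(k^{-A}).
$$
Replacing $\xi$ by $\beta$ in both places on the right costs $N^{-3/4+o(1)}$ and produces the term $\kappa(\beta)I_k(\beta,\theta)$ of \eqref{E:UV}.
\end{proof}

The difference of the two models is controlled by a square function. Put $\cQ_j=\N\cap(2^{j-1},2^j]$ and $G_k^j=U_k^{\cQ_j}-V_k^{\cQ_j}$.

\begin{lemma}\label{L:E2}
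For $j\geq0$ and $\xi\in\R$ we have $\sum_k|\widehat{G_k^j}(\xi)|^2\ll2^{-j}$, where the sum is over the large $k$ with $k^{2B}\geq2^j$.
\end{lemma}

\begin{proof}
Put $\Delta_k(\beta,\theta)=I_k(\beta,\theta)-I_k(\beta,0)I_k(0,\theta)$, so that
$$
\widehat{G_k^j}(\xi)=\sum_{q_\beta\in\cQ_j}\kappa(\beta)\Delta_k(\beta,\xi-\beta).
$$
Since $I_k(0,0)=1$, we have $|\Delta_k|\ll\min(1,N|\theta|)$. By \eqref{E:nonst}, also $|\Delta_k|\ll(N|\theta|)^{-1}$ unless $|\theta|\asymp|\beta s'(N)|$. For given $\beta$ and $\theta\neq0$ this exception occurs for $O(1)$ values of $k$, because $s'(2N)/s'(N)\to1/2$. Therefore
$$
\sum_k|\Delta_k(\beta,\theta)|^2\ll1
$$
uniformly in $\beta$ and $\theta$.

At most one $\beta$ with $q_\beta\in\cQ_j$ satisfies $|\xi-\beta|<4^{-j}/2$. As $|\kappa(\beta)|\ll2^{-j/2}$, its contribution is acceptable. By \eqref{E:nonst}, the remaining $O(4^j)$ terms contribute $O(16^j/N)=O(2^{-j}k^{10B}2^{-k})$ to $\widehat{G_k^j}(\xi)$, which is also acceptable.
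\end{proof}

The multiplier of $E_k^3$ need not be smaller than about $1/y_l$, a negative power of $\log k$, so we cannot sum over $k$. Instead we treat a whole block at once by a $TT^*$ argument.

\begin{lemma}\label{L:E3}
We have $\norm{\sup_{k\in\cK_l}|E_k^3\star f|}_2^2\ll(l\,2^l/y_l)\norm f_2^2$.
\end{lemma}

\begin{proof}
Write $J=J_l$, $\varepsilon=l2^l/y_l$ and $\Omega=\max(Q_l,W_l)$. The kernels $E_k^3$ are real. By linearization and duality it suffices to show that
\begin{equation}\label{E:TT}
\sum_{k,k'\in\cK_l}\big|\langle E_k^3*\widetilde{E_{k'}^3}*g_k,\,g_{k'}\rangle\big|\ll\varepsilon
\end{equation}
whenever $\norm g_2\leq1$ and the $g_k$ are the restrictions of $g$ to disjoint sets. Put $N'=2^{k'}$. We have
$$
E_k^3(t)=\psi_N(t)\sum_{q_\beta\in\cR_l}\pm\,\kappa(\beta)\,\widehat\omega_k(\beta)\,e(-\beta t),
$$
with signs that depend only on $q_\beta$ and $l$. Insert this into
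$$
E_k^3*\widetilde{E_{k'}^3}(t)=\int E_k^3(t+u)\,\overline{E_{k'}^3(u)}\,du
$$
to get a sum over pairs $\beta,\beta'$.

If $\beta\neq\beta'$, then $|\beta-\beta'|\geq\Omega^{-2}$. One integration by parts shows that
$$
\int\psi_N(t+u)\psi_{N'}(u)\,e((\beta'-\beta)u)\,du
$$
has $L^1(dt)$ norm $O(\Omega^22^{-J})$. There are $O(\Omega^4)$ such pairs. By \eqref{E:sizes}, their total has $L^1$ norm $O(J^{-3})$.

By Poisson summation, the pairs with $\beta=\beta'$ add up to
$$
\Psi_{k,k'}(t)\sum_{n\in\Z}\mathfrak S_l(n)\,\Theta_{k,k'}(t-n),\qquad\Psi_{k,k'}=\psi_N*\widetilde{\psi_{N'}},\quad\Theta_{k,k'}=\omega_k*\widetilde{\omega_{k'}}*\chi*\chi.
$$
Here $\Theta_{k,k'}$ is a probability density with $\sum_n\Theta_{k,k'}(t-n)\ll1$. Also $\Psi_{k,k'}(t)\ll L^{-1}\one_{|t|\ll L}$, where $L=\max(N,N')\geq2^J$. Apply Lemma~\ref{L:sing}. The part coming from $\tau_l$ has $L^1$ norm
$$
\int\Theta_{k,k'}(u)\sum_n\tau_l(n)\Psi_{k,k'}(n+u)\,du\ll J^{-3}.
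$$
Altogether, $|E_k^3*\widetilde{E_{k'}^3}|$ is at most $O(\varepsilon)\Psi_{k,k'}$ plus a function of $L^1$ norm $O(J^{-3})$.

The block has fewer than $J^2$ elements. So the second part contributes
$$
\ll J^{-3}\Big(\sum_k\norm{g_k}_2\Big)^2\leq J^{-1}\ll\varepsilon
$$
to \eqref{E:TT}. For the first part we may assume by symmetry that $k'\leq k$. The bound on $\Psi_{k,k'}$ and the disjointness of the supports give
$$
\sum_k\sum_{k'\leq k}\langle\Psi_{k,k'}*|g_k|,|g_{k'}|\rangle\ll\sum_k\langle|g_k|,\cM g\rangle\leq\langle|g|,\cM g\rangle\ll1.
$$
This proves \eqref{E:TT}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:main} in case {\rm(B)}]
Lemma~\ref{L:main} gives (a) and (b). We check (c) for each $E_k^i$. Fix an integer $m$ and a number $\rho$ with $m'<\rho<r$, so that $\cM_{m'}$ is bounded on $L^\rho$. Take $A=2r'$ and choose $B$ by Lemma~\ref{L:E1}.

By Lemma~\ref{L:hol}, $\norm{E_k^1}_1\ll(\log k)^{C_m}$. Interpolating with Lemma~\ref{L:E1}, we see that $E_k^1$ has operator norm $O(k^{-2})$ on $L^r$ and on $L^2$. This gives (c) for $E_k^1$.

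Next, $E_k^2=\sum_{2^j\leq Q_l}G_k^j$. Fix $j$ and let $k$ range as in Lemma~\ref{L:E2}. By that lemma and Plancherel's theorem, the square function $(\sum_k|G_k^j\star f|^2)^{1/2}$ has norm $O(2^{-j/2})$ on $L^2$. By Lemma~\ref{L:hol}, the maximal function $\sup_k|G_k^j\star f|$ has norm $O((j+1)^{C_m})$ on $L^\rho$. By interpolation its norm on $L^r$ decays exponentially in $j$. Summing over $j$ gives (c) for $E_k^2$.

Finally, by Lemmas~\ref{L:hol} and~\ref{L:main}, the operator $\sup_{k\in\cK_l}|E_k^3\star f|$ has norm $O(2^{C_ml})$ on $L^\rho$. The exponent $C_m$ does not depend on $D$. By Lemma~\ref{L:E3}, its norm on $L^2$ is $O(2^{-(D-2)l/2})$. Choose $D$ so large that interpolation gives the bound $O(2^{-l})$ on both $L^r$ and $L^2$. Summing over $l$ gives (c) for $E_k^3$.
\end{proof}

\begin{corollary}\label{C:flow}
Assume {\rm(A)} or {\rm(B)}, and let $(T_t)$ be a measure preserving flow on $Y$. Then $\norm{\sup_k|K_k\star F|}_r\ll\norm F_r$ for $1<r<2$. For $F\in L^2(Y)$, the sequence $K_k\star F$ converges almost everywhere to the projection of $F$ on the invariant functions.
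\end{corollary}

\begin{proof}
Transfer (a) and (c) to the flow. This gives the maximal inequality, and shows that $E_k\star F\to0$ almost everywhere for $F\in L^2$. By (b), $M_k\star F\to F$ if $F$ is invariant, and $M_k\star F\to0$ if $F=G-G\circ T_u$ with $G$ bounded. Such functions span a dense subspace of $L^2$, so (a) completes the proof.
\end{proof}

\section{Proof of main results}

We first return from flows to transformations.

\begin{proof}[Proof of Theorems~\ref{T:1}{\rm(i)} and~\ref{T:2}]
In Theorem~\ref{T:1}(i), either $\ord s>0$ and (A) holds, or $s$ is slow and (B) holds by Lemma~\ref{L:hardy}. So Corollary~\ref{C:flow} is available in all cases. Given a system and a function $f$, let $F(x,u)=f(x)$ on the suspension. Then
$$
K_k\star F(x,u)=\iint f(T^{\fl{t+u+v}}x)\,\chi(v)\,dv\,d\sigma_k(t).
$$
We compare this with $S_kf(x)=\int f(T^{\fl t}x)\,d\sigma_k(t)$.

\smallskip

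{\em Maximal inequality.} Let $f\geq0$ and $1<r<2$. Choose $\psi>0$ on $[1/2,1]$ and $\chi>0$ on $[-2,2]$. Then $S_kf(x)\ll K_k\star F(x,u)$ for every $u\in[0,1)$. Splitting the primes dyadically, we see that $\sup_N\cA_Nf$ is bounded by a constant times $\sup_kS_kf$, plus finitely many translates of $f$. Hence $\norm{\sup_N\cA_Nf}_r\ll\norm f_r$. It therefore suffices to prove convergence when $0\leq f\leq1$.

\smallskip

{\em Convergence.} Fix any $\psi$. Apply Corollary~\ref{C:flow} to the translation flow on $\R/\Z$ and the function $e(jt)$, $j\neq0$, choosing $\chi$ with $\widehat\chi(j)\neq0$. We get $\widehat\sigma_k(j)\to0$. Since $\widehat\sigma_k(0)\to1$, the measures $\sigma_k$ become equidistributed modulo $1$.

Let $0<\delta<1/4$, and choose $\chi$ with $\int_{|v|>\delta}\chi\leq\delta$. If $0\leq u\leq\delta$, $|v|\leq\delta$ and $\norm t>2\delta$, then $\fl{t+u+v}=\fl t$. So for all $x$ and all $u\in[0,\delta]$,
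$$
|K_k\star F(x,u)-S_kf(x)|\leq\delta\,\sigma_k(\R)+\sigma_k\{t:\norm t\leq2\delta\}\leq5\delta+o(1).
$$
By Corollary~\ref{C:flow} and Fubini's theorem, for almost every $x$ there is $u\in[0,\delta]$ with $K_k\star F(x,u)\to\E(f|\cI)(x)$. Letting $\delta\to0$ along a sequence, we obtain $S_kf\to\E(f|\cI)$ almost everywhere.

Now use a countable dense family of cutoffs $\psi$. For almost every $x$, the positive measures
$$
2^{-k}\sum_n\Lambda(n)f(T^{\fl{a(n)}}x)\,\delta_{n/2^k}
$$
converge vaguely on $(0,\infty)$ to $\E(f|\cI)(x)\,dv$. They give mass $O(\varepsilon)$ to $(0,\varepsilon)$. So their distribution functions converge, uniformly on $[1,2]$. Thus
$$
\frac1M\sum_{n\leq M}\Lambda(n)f(T^{\fl{a(n)}}x)\to\E(f|\cI)(x)\qquad(M\to\infty).
$$
By the prime number theorem, the left side differs from $\cA_Mf(x)$ by $o(1)$.
\end{proof}

Theorem~\ref{T:1}(ii) is the case $\lambda\neq0$ of the next proposition, by Lemma~\ref{L:hardy}. In its proof $N$ is an arbitrary real number.

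\begin{proposition}\label{P:sweep}
Let $a(t)=\lambda t+s(t)$ with $s$ slow. If $\lambda=0$, or if $w\prec\log_3t$, then $a$ is sweeping along the primes.
\end{proposition}

\begin{proof}
Let $0<\varepsilon<1$ and $N_0>0$, and put $\delta=\varepsilon/2$. We first construct a set $S\subset\Z$ of upper Banach density less than $\varepsilon$, and numbers $N_2>N_1\geq N_0$, such that for every $n\in\Z$ there is $N\in[N_1,N_2]$ with
\begin{equation}\label{E:sweep}
\#\{p\leq N:n+\fl{a(p)}\in S\}\geq(1-\varepsilon)\pi(N).
\end{equation}
We will choose a discrete set $\Gamma\subset\R$ with a period $V$, and large $N_1<N_2$ with $|s(N_2)-s(N_1)|=V$. We then put
$$
\bar w=\sup_{\delta N_1\leq t\leq N_2}w(t),\qquad R=1+\bar w\log(1/\delta),\qquad S=\{n\in\Z:\operatorname{dist}(n,\Gamma)\leq R\}.
$$

Suppose that $\lambda\neq0$. Take $y$ large and put
$$
W=\prod_{p\leq y}p,\qquad\Gamma=\{\lambda n:(n,W)=1\},\qquad V=|\lambda|W,\qquad N_1=W.
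$$
We claim that $\bar w=o(\log\log W)$ as $y\to\infty$. This is clear if $w$ is bounded. Otherwise $w\geq1$ eventually, so
$$
V=\int_{N_1}^{N_2}w(t)\,\frac{dt}t\geq\log(N_2/N_1).
$$
Then $\log N_2\ll W$, and $\bar w=o(\log_3N_2)=o(\log\log W)$. By Mertens' theorem, the upper Banach density of $S$ is at most $(2R+1)\phi(W)/V=o(1)$.

Suppose that $\lambda=0$. Take $V$ large and $\Gamma=V\Z$, and define $N_1,N_2$ by $|s(N_1)|=V$ and $|s(N_2)|=2V$. By \eqref{E:rv} we have $w\prec s$, so $\bar w=o(V)$. The upper Banach density of $S$ is at most $(2R+1)/V=o(1)$.

In both cases $\lambda p\in\Gamma$ for all primes $p>\delta N_1$. Given $n$, choose $N\in[N_1,N_2]$ with $n+s(N)\in V\Z$. For $\delta N<p\leq N$, the point $\lambda p+n+s(N)$ lies in $\Gamma$. Its distance from $n+\fl{a(p)}$ is at most $1+|s(p)-s(N)|\leq R$. As $\pi(\delta N)\leq\varepsilon\pi(N)$ for large $N$, this proves \eqref{E:sweep}.

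Now take an aperiodic system, and a Rokhlin tower $X_0,TX_0,\ldots,T^{h-1}X_0$ of measure at least $1-\varepsilon$. Let $Z'$ be the union of the levels $T^nX_0$ with $n\in S$. If $h$ is large, then $\mu(Z')\leq\varepsilon$. On all but boundedly many levels, \eqref{E:sweep} gives $\sup_{N\geq N_0}\cA_N\one_{Z'}\geq1-\varepsilon$. So for large $h$ this inequality holds outside a set of measure $2\varepsilon$.

Carry this out with $(\varepsilon2^{-i-1},i)$ in place of $(\varepsilon,N_0)$ for each $i\in\N$, and let $Z$ be the union of the resulting sets. Then $\mu(Z)<\varepsilon$. By the Borel--Cantelli lemma, $\limsup_N\cA_N\one_Z=1$ almost everywhere.
\end{proof}

\section{An application to subquadratic Hardy sequences}\label{S:5}

It remains to prove Theorem~\ref{T:3}. The only case not yet covered is that of a bounded perturbation of a linear function. It follows from the theorem of Bourgain and Wierdl by the argument of \cite{Les}, which we include.

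\begin{lemma}\label{L:bdd}
If $a$ is a Hardy function with $a(t)=\lambda t+\gamma+o(1)$ for some $\lambda,\gamma\in\R$, then $a$ is good along the primes.
\end{lemma}

\begin{proof}
Put $\cA_N^uf(x)=\pi(N)^{-1}\sum_{p\leq N}f(T^{\fl{\lambda p+u}}x)$. Apply the theorem of Bourgain and Wierdl to the time $\lambda$ map of the suspension. For almost every $x$, the averages $\cA_N^uf(x)$ converge for almost every $u\in\R$. Moreover,
$$
\int_0^1\norm{\sup_N|\cA_N^uf|}_r^r\,du\ll\norm f_r^r\qquad(r>1).
$$
Since $\fl{a(p)}-\fl{\lambda p+u}$ is bounded for $u\in[0,1]$, the maximal inequality for $\cA_N$ follows. So we may assume that $0\leq f\leq1$.

Let $\varepsilon>0$. There is an open interval of values $u$ for which $\fl{a(p)}=\fl{\lambda p+u}$ outside a set of primes of upper relative density at most $\varepsilon$. If $\lambda$ is irrational, any short interval about $\gamma$ will do, by Vinogradov's theorem that $(\lambda p)$ is equidistributed modulo $1$. If $\lambda$ is rational, then $\lambda p+\gamma$ takes finitely many values modulo $1$. We then take a short interval to the right or to the left of $\gamma$, according as $a(t)-\lambda t-\gamma$ is eventually non-negative or negative.

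It follows that $\limsup_N\cA_Nf-\liminf_N\cA_Nf\leq2\varepsilon$ almost everywhere. Let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:3}]
In cases (i) and (ii), $a$ is sweeping by Proposition~\ref{P:sweep} and Theorem~\ref{T:1}(ii) respectively. Suppose that neither case holds, and write $a=P+s$ as in Lemma~\ref{L:hardy}. Since $a\prec t^2$, the degree of $P$ is at most one.

If $s\to0$, then Lemma~\ref{L:bdd} applies. If $\ord s>0$, then $|a-P_1|\gg|s|$ for every $P_1\in\R[t]$, so Theorem~\ref{T:2} applies. Otherwise $s$ is slow and $P(t)=\lambda t$. Since (i) fails, $\lambda\neq0$. Since (ii) fails, the limit $\ell$ of Theorem~\ref{T:1} is positive, and part (i) of that theorem applies.
\end{proof}

\end{document}
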